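# The SL(N,ℂ)/SU(N) Wess–Zumino–Witten model near the critical level and its correspondence with Toda theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** The correlation functions of the $\mathbb H^3$ Wess–Zumino–Witten (WZW) model are Fourier transforms of Liouville correlation functions. We prove a correspondence of this kind in every rank. We construct the ${\rm SL}(N,\mathbb C)/{\rm SU}(N)$ model on the sphere at the levels $N<k<N+1$. We show that its $m$-point functions and the $\mathfrak{sl}_N$ Toda correlation functions with $(m-2)N(N-1)/2$ degenerate insertions are related by an explicit invertible transform, made of $N-1$ Fourier transforms. The weights must satisfy the Seiberg bounds of Toda theory and one integrability condition, which is automatic for $N\le3$. For every $N$, such weights exist when $k$ is close enough to the critical level $N$.

## 1. Introduction

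Ribault and Teschner [RT] found that one Fourier transform turns the correlation functions of the WZW model on $\mathbb H^3={\rm SL}(2,\mathbb C)/{\rm SU}(2)$ into Liouville correlation functions with extra degenerate fields. Hikida and Schomerus [HS] derived this from the path integral. Guillarmou, Kupiainen and Rhodes [GKR] proved it, for levels $k>3$, on every closed surface. The relation underlies the quantum analytic Langlands correspondence of Gaiotto and Teschner [GT].

### 1.1. The problem in higher rank

For ${\rm SL}(N,\mathbb C)/{\rm SU}(N)$ one expects Toda theory to replace Liouville theory. The difficulty is that the variables to be Fourier transformed now form a non-abelian group. Ribault [R] tested the natural candidate, Sklyanin's separation of variables. For $N=3$ he found that it matches the equations of the two theories only at the critical level. Formal path integral reductions between theories with different W-algebras appear in [CGHL]. The analytic transform at the critical level is studied in rank one in [AT], and its classical counterpart in higher rank in [DDX]. We know of no earlier invertible transform, even a formal one, between general WZW and Toda correlation functions for $N\ge3$.

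### 1.2. Probabilistic definition of the model

Throughout, $N\ge2$ and
$$k=N+\kappa,\qquad 0<\kappa<1 .$$
Let $\epsilon_a$ be the standard basis of $\mathbb R^N$. We identify vectors with their projections on $\mathfrak a=\{\sum x_a=0\}$, and set $e_i=\epsilon_i-\epsilon_{i+1}$, $\varpi_i=\epsilon_1+\dots+\epsilon_i$ and $\rho=\sum\varpi_i$. Let $U_n$ be the group of upper unitriangular $n\times n$ matrices.

A positive matrix of determinant one can be written $ve^\phi v^*$ with $v\in U_N$ and $\phi\in\mathfrak a$. For $N=2$ and $k>3$, [GKR] follow [GK]: $\phi$ is a free field, and $v_{12}$ is Gaussian with a covariance built from the chaos $e^{\langle e_1,\phi\rangle}$. For $\kappa<1$ this chaos is supercritical, and we use its atomic dual [BJRV]. The columns $v_j$ of $v$ then solve
$$\bar\partial v_{j+1}=\pi\, v_j\,\xi_j ,$$
where $\xi_j$ is a stable noise carried by the chaos $e^{\kappa\langle e_j,\phi\rangle}$. In free field language there is one dual screening operator for each simple root. For $N=2$ this operator was used formally in [GNN]. The precise definition is in Section 2.

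Fix distinct points $z_1,\dots,z_m\in\mathbb C$, $m\ge3$, and weights $\lambda_\ell\in\mathfrak a$ with
$$\langle\lambda_\ell,e_i\rangle<1\quad\text{for all }\ell,i.\tag{1.1}$$
The correlation function is the density of $(v(z_\ell))_\ell$:
$$\Omega_N(x)=\Big\langle\prod_\ell e^{\langle\lambda_\ell,\phi(z_\ell)\rangle}\,\delta\big(v(z_\ell)-x_\ell\big)\Big\rangle,\qquad x\in U_N^m .$$
For $g\in{\rm GL}(n,\mathbb C)$ and generic $x\in U_n$, write $gx=(g\cdot x)\,t\,\bar u$ with $g\cdot x\in U_n$, $t=t(g,x)$ diagonal and $\bar u$ lower unitriangular. Put $|t|^\lambda=\prod_{a\le n}|t_a|^{\lambda_a}$. If $|\det g|=1$, the real Jacobian of $x\mapsto g\cdot x$ is $|t|^{4\rho}$.

**Theorem 1.1.** *Under (1.1), $\Omega_N$ is well defined with values in $[0,\infty]$, and for $g\in{\rm SL}(N,\mathbb C)$,*
$$\Omega_N(x)=\prod_\ell|t(g,x_\ell)|^{4\rho-2\lambda_\ell}\;\Omega_N(g\cdot x).$$

More generally, a change of the holomorphic flag used in the construction multiplies the measure by the $2k$-th power of a determinant (Proposition 4.3). This is the expected anomaly at level $k$.

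### 1.3. The WZW–Toda correspondence

Put $D(z)=\prod(z-z_\ell)$, $\Delta=\prod_{\ell<\ell'}(z_\ell-z_{\ell'})$ and
$$s_j=\Big\langle\sum_\ell\lambda_\ell-2\rho,\varpi_j\Big\rangle-\kappa(m-2)\binom{N-j}2 .$$
The **admissibility bounds** are (1.1) and
$$s_j>0,\qquad \Big\langle\sum_\ell\lambda_\ell-2\rho,\varpi_j\Big\rangle<m-1,\qquad 1\le j<N.\tag{1.2}$$

**Bundles.** For $\mathbf d\in\mathbb Z^n$ let $E_{\mathbf d}=\bigoplus\mathcal O(d_a)$. Its sections are vectors $\mathsf s$ with $\mathsf s_a=O(z^{d_a})$ at infinity. We call $\mathbf d$ *balanced* if its entries differ by at most one.

Let $H_{\mathbf d}$ be the space of $f=(f_a)_{a<n}$ with $f_a\in{\rm span}\{z^{-j}:1\le j<d_n-d_a\}$. The conditions
$$\mathsf s_n=O(z^{d_n}),\qquad \mathsf s_a-f_a\mathsf s_n=O(z^{d_a})\quad(a<n)$$
define an extension $E_{\mathbf d,f}$ of $\mathcal O(d_n)$ by $E_{(d_1,\dots,d_{n-1})}$. For large $j$, the monomial bases of the subbundle and of the quotient give a volume form on $H^0(E_{\mathbf d,f}(j))$.

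An isomorphism $g:E_{\mathbf d^*}\to E_{\mathbf d,f}$ is a polynomial matrix with constant determinant. If $|\det g|=1$, let $\theta(g)$ be its determinant on these spaces of sections. The modulus $|\theta(g)|$ does not depend on $j$, because $H^0(E(j+1))/H^0(E(j))$ is the fibre at infinity.

**The transform.** For $1\le n\le N$ let $q_n=(m-2)(N-n)$. Let $\mathbf d^{(n)}$ be the nondecreasing balanced $n$-tuple with sum $-(m-2)\binom{N-n}2$. Let $W_n$ be the space of rows of polynomials $\omega$ with $\deg\omega_a\le q_n-d^{(n)}_a$. Polynomial spaces always carry the Lebesgue measure of their coefficients.

A generic $\omega\in W_n$ is the last row of an isomorphism
$$g:E_{\mathbf d^{(n)}}\longrightarrow E_{(\mathbf d^{(n-1)},q_n),f},\qquad\det g=1.$$
For $n=N$ we use only $g=1$ and $f=0$. Given $x\in U_n^m$, write
$$g(z_\ell)\cdot x_\ell=\begin{pmatrix}x'_\ell&\gamma_\ell\\0&1\end{pmatrix},\qquad t_\ell=t(g(z_\ell),x_\ell).$$
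For $\eta\in W_{n-1}$ set
$$[\eta;\gamma,f]=\sum_\ell\frac{\eta(z_\ell)\gamma_\ell}{D'(z_\ell)}+\mathop{\rm Res}_{z=\infty}\frac{\eta f}{D}.$$

The space $W_1$ consists of the polynomials of degree at most $\nu=(m-2)\binom N2$. For $\eta=A\prod_{a=1}^\nu(z-y_a)$ and $\alpha_\ell=\lambda_\ell+\kappa\rho$, put
$$\Omega_1(\eta)=|A|^{-2s_1}\,\Theta\;\Big\langle\prod_{\ell=1}^mV_{\alpha_\ell}(z_\ell)\prod_{a=1}^\nu V_{-\kappa\varpi_1}(y_a)\Big\rangle^{\rm Toda},\tag{1.3}$$
$$\Theta=\prod_{\ell<\ell'}|z_\ell-z_{\ell'}|^{2\langle\lambda_\ell+\lambda_{\ell'}+\kappa\rho,\rho\rangle}\prod_{\ell,a}|z_\ell-y_a|^{-2\langle\alpha_\ell,\varpi_1\rangle}\prod_{a<a'}|y_a-y_{a'}|^{2\kappa(N-1)/N}.$$
The Toda correlation function is the probabilistic one of [CRV], recalled in (2.4). The fields $V_{-\kappa\varpi_1}$ are fully degenerate. Our main result is the following.

**Theorem 1.2 (WZW–Toda correspondence).** *Assume (1.1) and (1.2). Then $\Omega_N$ and $\Omega_1$ are locally integrable. There are nonnegative locally integrable functions $\Omega_n(x;\omega)$ on $U_n^m\times W_n$, $1<n<N$, such that for $2\le n\le N$,*
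$$\Omega_n(x;\omega)=\frac{\prod_\ell|t_\ell|^{4\rho-2\lambda_\ell}}{|\theta(g)|^{2(\kappa+n)}}\cdot\frac{1}{\pi^{2\dim W_{n-1}}|\Delta|^{2(n-1)}}\int_{W_{n-1}}e^{2i\,{\rm Im}[\eta;\gamma,f]}\,\Omega_{n-1}(x';\eta)\,d\eta.\tag{1.4}$$
*Every step is invertible. In particular, the WZW correlation function and the Toda correlation function (1.3) determine each other.*

Formula (1.4) is read as follows. Divided by the first fraction, the left side is a function of $(x',\gamma,f)$ that does not depend on the choice of $g$. After integration of $x'$ against a test function, the integral is a Fourier transform of tempered distributions.

**The case $N=3$.** Here $\omega=(\omega_1,\omega_2)$ has degrees at most $m-2$, and $|\theta|$ is the modulus of the resultant $\mathcal R(\omega_1,\omega_2)$. The step $n=3$ is the plain Fourier transform in the last column of $x$. With $L_\ell=\omega_1(z_\ell)x_\ell+\omega_2(z_\ell)$, the step $n=2$ reads
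$$\Omega_2(x;\omega)=\frac{\prod_\ell|L_\ell|^{2\langle\lambda_\ell,e_1\rangle-4}}{\pi^{6m-10}|\Delta|^2\,|\mathcal R(\omega_1,\omega_2)|^{2k-2}}\int e^{2i\,{\rm Im}\,\Phi}\,\Omega_1(\eta)\,d\eta,$$
$$\Phi=\sum_\ell\frac{\eta(z_\ell)}{D'(z_\ell)\omega_1(z_\ell)L_\ell}+\sum_{\omega_1(w)=0}\frac{\eta(w)}{D(w)\omega_1'(w)\omega_2(w)}.$$
A factor depending on the level sits between the two Fourier transforms. So this is not the transform tested in [R].

**The range of levels.** Condition (1.1) and the bounds $s_j>0$ are exactly the Seiberg bounds for (1.3). For $N\ge3$ they force $\kappa<1/(N-2)$, since $\langle\lambda_\ell,\varpi_1\rangle<(N-1)/2$. Thus this Toda correlation function exists as a probabilistic object only near the critical level, which is why we work there.

For $N\le3$ the second bound in (1.2) follows from (1.1), so the theorem covers the whole Seiberg range. For $N=2$ it is the formula of [GKR] in the complementary range $2<k<3$. For $N\ge3$ and any $m\ge3$, admissible weights exist as soon as $\kappa\binom{N-1}2<1$. One can take equal weights with $\sum\lambda_\ell-2\rho=t(\epsilon_1-\epsilon_N)$ and $\kappa(m-2)\binom{N-1}2<t<m-2$. We do not treat higher genus, the Knizhnik–Zamolodchikov equations, or the limit $k\to N$.

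### 1.4. Strategy

Expanding one column at a time is the method of Piatetski-Shapiro and Shalika [S], made geometric by Laumon [L]. Frenkel [F, §6.7] suggested it as a separation of variables at the critical level. Here the Fourier transform in the last column produces a model of lower rank with a source $\omega$. To iterate, one must rebuild that model along the kernel of $\omega$, a subbundle of a different degree.

The analytic core is Theorem 3.1: the reciprocal of the Cauchy transform of a stable noise over chaos is again such a transform. Section 4 lifts this to all ranks, and Section 5 proves Theorem 1.2.

## 2. Preliminary background and construction

### 2.1. Free field and insertions

Let $h$ be the $\mathfrak a$-valued Gaussian free field with
$$\mathbb E\langle a,h(z)\rangle\langle a',h(w)\rangle=\tfrac2\kappa\langle a,a'\rangle\log\frac{|z|_+|w|_+}{|z-w|},\qquad|z|_+=\max(1,|z|).$$
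Let $\mathsf F_\sigma$ be the law of $\phi=h+c+\frac2\kappa\sigma\log|z|_+$, where $c\in\mathfrak a$ has the measure $e^{\langle\sigma,c\rangle}dc$. For a finite set $S=\{z_\ell\}$ with weights $\lambda_\ell$, define
$$\mathsf F^S_\sigma=\prod_{\ell<\ell'}|z_\ell-z_{\ell'}|^{-\frac2\kappa\langle\lambda_\ell,\lambda_{\ell'}\rangle}\;\Big(\phi\mapsto\phi-\tfrac2\kappa\sum_\ell\lambda_\ell\log|\cdot-z_\ell|\Big)_*\mathsf F_{\sigma+\sum\lambda_\ell}.\tag{2.1}$$
By Cameron–Martin, this is the limit of $\prod_\ell\varepsilon^{|\lambda_\ell|^2/\kappa}e^{\langle\lambda_\ell,\phi_\varepsilon(z_\ell)\rangle}\mathsf F_\sigma$, where $\phi_\varepsilon$ is the circle average. Probabilistic terms are also used for these infinite measures.

### 2.2. Chaos and stable noise

Let $\mathsf m_i(dw)=\lim\varepsilon^{2\kappa}e^{\kappa\langle e_i,\phi_\varepsilon(w)\rangle}dw$. Since $\kappa<1$, this chaos is subcritical. We use the following standard facts [RV], [DKRV]. The measure has full support and no atoms, and the mass of a disc has all negative moments. Without insertions, $|w-y|^{-t}$ is locally integrable against it for fixed $y$ and $t<2+2\kappa$. Finally,
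$$\mathsf m_j(dy)\,\mathsf F^S_\sigma=\mathsf F_\sigma^{S\cup y}\,dy,\qquad y\text{ carrying the weight }\kappa e_j.\tag{2.2}$$

Given $\phi$, let $M_i=\sum\tau\delta_w$ be independent Poisson sums with intensities $\frac{\pi}{\Gamma(1+\kappa)}\tau^{-1-\kappa}d\tau\,\mathsf m_i(dw)$. Multiply each $\sqrt\tau$ by an independent standard complex Gaussian to get $\zeta$, and put $\xi_i=\sum\zeta\delta_w$. The pairs $(w,\zeta)$ are Poisson with intensity $|\zeta|^{-2-2\kappa}d\zeta\,\mathsf m_i(dw)$. We call $\mathsf m_i$ the *control* of $\xi_i$. Then $\psi\xi_i$ has control $|\psi|^{2\kappa}\mathsf m_i$.

For $\psi\in L^2(M_i)$, the integral $\xi_i(\psi)$ is a Gaussian series given $M_i$, and
$$\mathbb E[e^{2i\,{\rm Im}\,\xi_i(\psi)}|\phi]=\mathbb E[e^{-\int|\psi|^2dM_i}|\phi]=e^{-\Lambda\int|\psi|^{2\kappa}d\mathsf m_i},\qquad\Lambda=\frac{\pi\Gamma(1-\kappa)}{\kappa\Gamma(1+\kappa)}.\tag{2.3}$$
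If the last integral is finite, the numbers $j=|\psi(w)|^2\tau$ are the jumps of a $\kappa$-stable subordinator up to a finite time. For $q\in(\kappa,1)$ we then have $\sum j^q<\infty$, and the mean of $\sum j^q/(\sum j)^q$ is a finite constant depending only on $q,\kappa$ [PY].

The Toda correlation function of insertions $S$ is
$$\Big\langle\prod V\Big\rangle^{\rm Toda}=\int e^{-\Lambda\sum_i\mathsf m_i(\mathbb C)}\,d\mathsf F^S_{-2(1+\kappa)\rho}.\tag{2.4}$$
This is the function of [CRV] in the flat normalisation. The coupling there is $\sqrt{2\kappa}$, and the weights there are ours multiplied by $\sqrt{2/\kappa}$.

### 2.3. The WZW measure

For $r\ge-1$ put
$$K_r(z,w)=\frac1{z-w}\Big(\frac{1+z\bar w}{1+|w|^2}\Big)^{r+1},$$
and put $K_r=K_{-1}$ for $r<-1$. For $r\ge-1$, $K_r$ has residue one at $z=w$ and is $O(z^r)$ at infinity. Write $K_r\xi=\int K_r(\cdot,w)\xi(dw)$.

**Definition 2.1.** Let $n\le N$, let $\mathbf d\in\mathbb Z^N$ have $(d_1,\dots,d_{n-1})$ balanced, and let $S$ satisfy (1.1). The rank $n$ measure $\mathbb M^S_{\mathbf d}$ is obtained as follows. Sample $\phi$ from $\mathsf F^S_{\kappa\mathbf d-2\rho}$, then the noises. For $a<j\le n$, sample a polynomial $p_{aj}$ of degree at most $d_a-d_j$ from Lebesgue measure (it is $0$ if $d_a<d_j$). Define $v\in U_n$ and $f\in H_{\mathbf d}$ by
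$$v_{aj}=p_{aj}+K_{d_a-d_j}(v_{a,j-1}\xi_{j-1}),\qquad f_a(z)=\sum_{s=0}^{d_n-d_a-2}z^{-s-1}\int w^sv_{a,n-1}\,\xi_{n-1}(dw).$$

The WZW model is the case $n=N$, $\mathbf d=0$. The entries $d_j$ with $j>n$ affect only $\phi$. They stay fixed in Sections 2 to 4, and we omit them.

Let $\delta(z,w)=|z-w|/\sqrt{(1+|z|^2)(1+|w|^2)}$. For an atom of $M_i$ put $\tilde\tau=\tau(1+|w|^2)^{d_{i+1}-d_i-2}$. Measure an entry of degree $r$ in the norm $|\cdot|^2(1+|z|^2)^{-r}$. In these norms, each Cauchy transform contributes a factor at most $\tilde\tau\,\delta(z,w)^{-2}$ to a conditional variance (locally up to a constant when $r<-1$). The next two lemmas, proved in the appendix, therefore make the definition meaningful.

**Lemma 2.2.** *Take a finite tree with root placed at $z$, whose other vertices have distinct labels $i$. Sum $\prod\tilde\tau\prod_{\rm edges}\delta^{-2}$ over all ways of placing each labelled vertex at an atom of its $M_i$. The sum is almost surely finite for each fixed $z$, including $z\in S$. If $j$ is not a label, it is also finite for $\mathsf m_j$-almost every $z$, and hence at all atoms of $M_j$.*

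**Lemma 2.3.** *The law of $(v(z_\ell))_\ell$ is absolutely continuous.*

### 2.4. Gauge action and Hecke modifications

The *record* of a configuration consists of the matrices $v(z_\ell)$, the measures $\mathsf m_j$ for $j>n$, and, if $n<N$, the functional
$$\mathcal I(\omega)=\int|\omega v_n|^{2\kappa}d\mathsf m_n$$
on measurable rows $\omega$. A rational matrix $g$ that is regular and invertible on $S$ acts on records by
$$v(z_\ell)\mapsto g(z_\ell)\cdot v(z_\ell),\qquad\mathcal I\mapsto\mathcal I(\cdot\,g).$$
We write $g\star\mathbb M$ for the image of $\prod_\ell|t(g(z_\ell),v(z_\ell))|^{2\lambda_\ell}\,\mathbb M$. Since $t$ is a cocycle, this is a group action. Identities involving $\star$ concern laws of records.

**Lemma 2.4 (Hecke modification).** *Add to $S$ a point $y$ of weight $\kappa\epsilon_n$. Put $x=(v_{an}(y))_{a<n}$ and*
$$h_x=\begin{pmatrix}1&-x\\0&z-y\end{pmatrix},\qquad\phi^+=\phi+\epsilon_n\log|z-y|^2,\qquad v^+=h_x\cdot v .$$
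*After weighting by $\prod_\ell|z_\ell-y|^{2\langle\lambda_\ell,\epsilon_n\rangle}$, as in $h_x\star$, the pair $(\phi^+,v^+)$ has law $\mathbb M^S_{\mathbf d+\epsilon_n}$. The $x_a$ with $d_a\ge d_n$ are independent Lebesgue variables. The other $x_a$ equal $-\int v_{a,n-1}\xi^+_{n-1}$, where $\xi^+_{n-1}=\xi_{n-1}/(w-y)$. Moreover $f_a^+=(f_a-x_a)/(z-y)+O(z^{d_a-d_n-1})$.*

*Proof.* The law of $\phi^+$ follows from (2.1), and $\xi^+_{n-1}$ has the right control. Only the last column changes, to $(v_{an}-x_a)/(z-y)$. As a function of $z$,
$$\frac{K_r(z,w)-K_r(y,w)}{z-y}-\frac{K_{r-1}(z,w)}{w-y}$$
is a polynomial of degree at most $r-1$, and it is zero if $r\le0$. The map $p\mapsto(p(y),(p-p(y))/(z-y))$ preserves Lebesgue measure. This gives the law. The formula for $f^+$ follows from $(w-y)\xi^+_{n-1}=\xi_{n-1}$. ∎

## 3. Inversion of the Cauchy transform

Fix $i$ and write $e=e_i$. Let $\mathbb P^S_r$ be the law of $\phi$ and $\gamma=v_{i,i+1}=p+K_r\xi_i$, where $r=d_i-d_{i+1}$. Exchanging $d_i$ and $d_{i+1}$ gives $\mathbb P^S_{-r}$. In this section we only require $a_\ell:=\langle\lambda_\ell,e\rangle<1$. We omit $S$ when it is empty.

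Given $M=M_i$ and $p$, the variable $\gamma(z)$ is Gaussian. Its standard deviation $s(z)$ is locally bounded below. Fix $q\in[\frac12,1)$ with $q>\kappa$. For compact $K$, subadditivity of $x^q$ gives
$$\int_Ks(z)^{2q}dz\le C\sum\tilde\tau^{\,q}<\infty.\tag{3.1}$$
Hence $\gamma$, $1/\gamma$ and $\log|\gamma|$ are locally integrable.

Up to the polynomial part of $K_r$, the circle averages of $K_r\xi_i$ around $y$ are the partial sums over $|w-y|>\varepsilon$. By martingale convergence, $\gamma(y)$ is the almost sure limit of the disc averages of $\gamma$. We take this limit as its definition, so that it is a measurable function of $(\gamma,y)$. Define the involution
$$T(\phi,\gamma)=(\phi',\gamma')=(\phi-e\log|\gamma|^2,\,1/\gamma).$$

**Theorem 3.1 (Inversion).** *Let $r\in\{-1,0,1\}$ and $J=\prod_\ell|\gamma(z_\ell)|^{-2a_\ell}$. Then $T_*(J\,\mathbb P^S_r)=\mathbb P^S_{-r}$, and $\gamma'(z_\ell)=1/\gamma(z_\ell)$. For $j\ne i$, the chaos of $\phi'$ is $\mathsf m'_j=|\gamma|^{-2\kappa\langle e_j,e\rangle}\mathsf m_j$, and $\gamma'=1/\gamma$ holds $\mathsf m_j$-almost everywhere.*

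The component of $\phi$ orthogonal to $e$ is independent and unchanged. So until the last step we take $N=2$ and write $X=\langle e,\phi\rangle$. Its zero mode has weight $e^{(\kappa r/2-1)c}dc$. Fix a radial test function $\psi_0\ge0$ of integral one.

### 3.1. A Ward identity

We work under $\mathbb P_{-1}$. For $u(z)=Az+B$ put
$$G_u(\phi,\gamma)=\Big(\phi-e\log|1-u\gamma|^2,\ \frac\gamma{1-u\gamma}\Big).$$
Then $T$ conjugates $G_u$ to the translation $\gamma\mapsto\gamma-u$. The holomorphic derivative of $G_{tu}$ at $t=0$ is the derivation $\mathcal V$ with
$$\mathcal V\gamma=u\gamma^2,\qquad\mathcal V\bar\gamma=0,\qquad\mathcal VX=2u\gamma.$$

The set $\mathcal S=\{|\gamma(y_0)|\le R,\ X(\psi_0)\ge-R\}$ has finite measure, and
$$\int_K|\gamma|\quad\text{is integrable on }\mathcal S.\tag{3.2}$$
Indeed, Gaussian regression on $\gamma(y_0)$ gives $\mathbb E[|\gamma(z)|1_{|\gamma(y_0)|\le R}\,|\,M]\le2R\,s(z)/s(y_0)$. We have $s(y_0)^2\ge c\sum\tilde\tau$. By (3.1) and Section 2.2, $\int_Ks/s(y_0)$ has bounded conditional mean given $X$.

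**Lemma 3.2.** *If $O$ is a smooth compactly supported function of $X(\psi_0),\dots,X(\psi_p)$ and $\gamma(y_0),\dots,\gamma(y_p)$, then $\mathbb P_{-1}[\mathcal VO]=0$.*

*Proof.* Write $O$ as an integral over $\mu$ of $O_\mu=F(X)e^{2i\,{\rm Im}\sum\mu_\ell\gamma(y_\ell)}$, with $F$ rapidly decreasing in $\mu$. Put $\omega(w)=\sum\mu_\ell/(y_\ell-w)$, $Q=\int|\omega|^2dM$ and $F'=\delta F/\delta X$. Gaussian integration gives
$$\mathbb E[\mathcal VO_\mu|X,M]=e^{-Q}\Big\{F\iint\frac{(u\omega)(w)-(u\omega)(w')}{w-w'}\bar\omega(w)\bar\omega(w')\,dM\,dM-2\iint\frac{u(z)F'(z)}{z-w}\bar\omega(w)\,dz\,dM\Big\}.$$
With absolute values inside the $M$-integrals, this is at most a rapidly decreasing function of $\mu$ times $1+\sum_\ell s(y_\ell)^2Qe^{-Q}$. Also $\int s(y_\ell)^2Qe^{-Q}d\mu_\ell\le C$. So Fubini's theorem applies, and we may fix a generic $\mu$.

Put $\varrho=\Lambda|\omega|^{2\kappa}$, $\mathsf n=\varrho\,\mathsf m$, $I=\mathsf n(\mathbb C)$ and $\beta=u/\omega$. We average over $M$ with Mecke's formula [LP]. This replaces $e^{-Q}$ by $e^{-I}$ and each $\bar\omega\,dM$ by $\kappa\,d\mathsf n/\omega$. The diagonal $w=w'$ adds $\kappa(1-\kappa)F\int(u\omega)'\omega^{-2}d\mathsf n$. Now use
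$$\frac{(u\omega)(w)-(u\omega)(w')}{(w-w')\omega(w)\omega(w')}=-\frac{\beta(w)-\beta(w')}{w-w'}+\frac A{\omega(w)}+\frac A{\omega(w')},$$
$$(1-\kappa)\frac{(u\omega)'}{\omega^2}=-\frac{\partial(\beta\varrho)}\varrho+(2-\kappa)\frac A\omega,\qquad\frac{u(z)}{z-w}=\frac{u(w)}{z-w}+A.$$
We obtain $\mathbb E[\mathcal VO_\mu|X]=\kappa e^{-I}(2A\,\mathcal Z_2-\mathcal Z_1)$, where
$$\mathcal Z_1=F\int\partial(\beta\varrho)\,d\mathsf m+\kappa F\iint\frac{\beta(w)-\beta(w')}{w-w'}\,d\mathsf n\,d\mathsf n-2\iint\frac{\beta(w)F'(z)}{w-z}\,dz\,\mathsf n(dw),$$
$$\mathcal Z_2=\Big(\kappa IF+(1-\tfrac\kappa2)F-\int F'\Big)\int\frac{d\mathsf n}\omega .$$

It remains to show that $e^{-I}\mathcal Z_1$ and $e^{-I}\mathcal Z_2$ integrate to zero. Integration by parts, in $c$ and then in the Gaussian field as in [KRV], gives
$$\int\big(\partial_cH-(1+\tfrac\kappa2)H\big)d\mathsf F=0,\qquad\int H\,\partial X(w)\,d\mathsf F=-\frac2\kappa\iint\frac{H'(z)}{w-z}\,dz\,d\mathsf F.$$
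In the second formula, the terms in $\partial\log|w|_+$ have cancelled by the first. The first formula with $H=Fe^{-I}\int d\mathsf n/\omega$ handles $\mathcal Z_2$.

For $\mathcal Z_1$, first multiply $\varrho$ by a cutoff that vanishes near the zeros and poles of $\omega$ and near $\infty$. Mollify $X$ radially, and apply the second formula to
$$0=\int Fe^{-I}\Big(\int\partial(\beta\varrho\,e^{\kappa X})\,dw\Big)d\mathsf F.$$
After symmetrisation in $w,w'$, the double integral has a bounded kernel, which converges off the diagonal to the divided difference of $\beta$. Since $\mathsf m$ has no atoms and $I^2e^{-I}$ is bounded, we can remove the mollification. This gives $\int e^{-I}\mathcal Z_1\,d\mathsf F=0$ for the truncated $\varrho$.

To remove the cutoff, let $Y(w)=1+|w|+\sum_{\omega(y)=0}|w-y|^{-2}$. Uniformly in the cutoff, $|\partial(\beta\varrho)|\le C\varrho Y$. The divided difference of $\beta$ is at most $C(Y(w)+Y(w'))$. So all terms are dominated by $C\int Yd\mathsf n$. This has finite mean, because $\mathsf m$ has mean density $C|w|_+^{2\kappa-4}$ given $c$. ∎

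**Proposition 3.3.** *$\mathbb P_{-1}$ is invariant under every $G_u$.*

*Proof.* It suffices to treat $u=A(z-y_0)$, whose flow fixes $\gamma(y_0)$. Put $X^*=X-2\log(1+|\gamma|^2)$. Consider smooth functions $O$, bounded together with their derivatives, of finitely many variables
$$\gamma(y_0),\qquad X^*(\psi_j),\qquad\int\chi_j(z,\gamma(z))\,dz\quad\text{with }\chi_j\in C_c^\infty(\mathbb C\times\mathbb P^1),$$
and require $\gamma(y_0)$ and $X^*(\psi_0)$ to be bounded on the support. The map $G_{tu}$ changes $X^*$ by a smooth function of $(z,\gamma)\in\mathbb C\times\mathbb P^1$. So this class is stable under the flow, and $\mathcal VO$ is bounded. Each such $O$ is supported in some set $\mathcal S$.

Replace the integrals of functions of $\gamma(z)$ by averages over $P$ independent uniform points $y_j$ of a large disc $K$. The new observable $O_P$ is still supported in $\mathcal S$, and
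$$|\mathcal VO_P|\le C\Big(1+\int_K|\gamma|+\frac1P\sum|\gamma(y_j)|\Big).$$
The same bound, with a constant depending on $P$, controls the errors made by cutting $O_P$ off to compact support. By (3.2) and Lemma 3.2, $\mathbb P_{-1}[\mathcal VO_P]=0$. The law of large numbers in $L^1$ gives $\mathbb P_{-1}[\mathcal VO]=0$.

For real $O$, the real function $t\mapsto\mathbb P_{-1}[O\circ G_{tu}]$ thus has zero holomorphic derivative, so it is constant. These observables determine the measure. ∎

### 3.2. Change of degree

**Proposition 3.4.** $T_*\mathbb P_{-1}=\mathbb P_1$.

*Proof.* Let $\Pi$ be a continuous projection of $L^1_{\rm loc}$ onto the affine functions. By Proposition 3.3, $\mathbb Q=T_*\mathbb P_{-1}$ is the product of Lebesgue measure on $\Pi\gamma$ and a measure $\bar{\mathbb Q}$ on $(\phi,\gamma-\Pi\gamma)$. This measure is $\sigma$-finite, because a lower bound on $X^*(\psi_0)$ defines a set of finite measure and is preserved, up to a constant, by bounded translations. Likewise $\mathbb P_1=du\otimes\bar{\mathbb P}_1$.

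Let $O\ge0$ be a bounded continuous function of $(\phi,\gamma-\Pi\gamma)$, supported where $X(\psi_0)$ is bounded. Let $U$ be a ball of affine functions. For all $R$,
$$|U|\,\bar{\mathbb Q}[O]=R^{-4}\,\mathbb Q[O\,1_{\Pi\gamma\in RU}].\tag{3.3}$$
We compute the right side as $R\to\infty$. Primes denote variables under $\mathbb P_{-1}$.

Encode an atom $(w,\zeta)$ of $\xi'$ by $u=(z-w)/\zeta=Az+B$, and put $\|u\|^2=|A|^2+|B|^2$. Apply Mecke's formula, (2.2) and (2.1), and shift the zero mode by $e\log|\zeta|^2$. The shift produces the factor $|\zeta|^{2\kappa-4}$, and $|\zeta|^{-6}d\zeta\,dw=du$. Therefore
$$\mathbb P_{-1}\Big[\sum_{\rm atoms}H(u,\phi',\gamma')\Big]=\int du\int H\Big(u,\ \phi-e\log|u|^2,\ \frac{u-\gamma_w}{u^2}\Big)\,d\bar{\mathbb P}_1.\tag{3.4}$$
Here the remaining noise is $-\xi/u^2$, where $\xi$ is the noise of $\bar{\mathbb P}_1$, and
$$\gamma_w(z)=\int\frac{(z-w)^2}{(w'-w)^2}\,\frac{\xi(dw')}{z-w'}.$$
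This function differs from $K_1\xi$ by an affine function. The map $T$ sends the configuration in (3.4) to
$$\Big(\phi-e\log|1-\gamma_w/u|^2,\ \ u+\frac{\gamma_w}{1-\gamma_w/u}\Big).$$
Put $u=Ru_1$. As $R\to\infty$, this pair minus $(0,u)$ tends to $(\phi,\gamma_w)$ in $L^1_{\rm loc}$, locally in measure in $u_1$. To see this, average over $A$ in an annulus with $w$ fixed. The averages of $|t/(A-t)|$ and $|\log|1-t/A||$ are $O(1)$ and $O(\log(2+|t|))$, and they vanish as $t\to0$.

*Lower bound.* Apply (3.4), keeping only the atom with the smallest $\|u\|$. On the right side of (3.4), all other atoms have norm at least of order $R^2$, so this restriction disappears in the limit. Fatou's lemma and (3.3) give $\bar{\mathbb Q}[O]\ge\bar{\mathbb P}_1[O]$.

*Upper bound.* Let
$$\mathcal E=\{|X'(\psi_0)+4\log R|\le1/\delta\},\qquad\mathcal E'=\{|R\gamma'(\psi_0)|\ge\delta\}.$$
Fix $(\phi,\gamma-\Pi\gamma)$ and let $\Pi\gamma=Ru_1$. In measure in $u_1$, the two quantities defining these events converge. The second limit is $\int\psi_0/u_1$, which is almost everywhere nonzero. By Fatou's lemma, $|U|\bar{\mathbb Q}[O]$ is at most the supremum over $\delta$ of the lower limit of (3.3) restricted to $\mathcal E\cap\mathcal E'$.

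Fix $\delta$. Since $\int\psi_0\log|u|=\log\|u\|+O(1)$, formula (3.4) gives
$$\mathbb P_{-1}\Big[1_{\mathcal E}\sum_{\rm atoms}G(u)\Big]\le C\int G(u)\,\|u/R\|^{2\kappa-4}du .$$
So the part of $\mathcal E$ with an atom of norm at most $\varepsilon R$ has measure $O(\varepsilon^{2\kappa}R^4)$. The atoms have independent uniform phases, and $|\int\psi_0/u|\le C/\|u\|$. By Chebyshev's inequality, the part of $\mathcal E\cap\mathcal E'$ where all norms exceed $R/\varepsilon$ has measure $O(\varepsilon^{2-2\kappa}R^4)$.

On the rest there is an atom with $\varepsilon\le\|u\|/R\le1/\varepsilon$. Bound its indicator by the sum in (3.4). The integral then runs over a set of finite measure in $(u_1,\phi,\xi)$, and dominated convergence bounds its limit by $|U|\bar{\mathbb P}_1[O]$. Letting $\varepsilon\to0$ gives $\bar{\mathbb Q}[O]\le\bar{\mathbb P}_1[O]$. ∎

### 3.3. Insertions and end of the proof

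**Lemma 3.5.** *If $|r|\le1$ and $T_*\mathbb P_r=\mathbb P_{-r}$, then the first two assertions of Theorem 3.1 hold for $\pm r$ and every $S$.*

*Proof.* In this proof the subscript $\varepsilon$ denotes a disc average, and $L_\varepsilon=(\log|\cdot|)_\varepsilon$. Up to a constant independent of $r$, tilting by $\prod e^{\langle\lambda_\ell,\phi_\varepsilon(z_\ell)\rangle}$ gives the measure $\mathbb P_r^{S,\varepsilon}$ defined with $L_\varepsilon$ in the shift (2.1). The hypothesis yields
$$T_*(J_\varepsilon\mathbb P^{S,\varepsilon}_r)=\mathbb P^{S,\varepsilon}_{-r},\qquad J_\varepsilon=\prod_\ell e^{-a_\ell(\log|\gamma|^2)_\varepsilon(z_\ell)}.$$
Couple these measures through $\gamma^\varepsilon=p+K_r(\mathsf w_\varepsilon\xi)$, where $\xi$ is the noise of the unshifted field and $\mathsf w_\varepsilon=\exp(-\frac1\kappa\sum a_\ell L_\varepsilon(\cdot-z_\ell))$. We claim that
$$\sum_{\rm atoms}\tau^q\mathop{\rm avg}_{|z-z_\ell|<\varepsilon}\big|K_r(z,w)\mathsf w_\varepsilon(w)-K_r(z_\ell,w)\mathsf w_0(w)\big|^{2q}\longrightarrow0 .$$
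Each term tends to zero. For $w$ near $z_\ell$, it is at most $C\tau^q\max(1,|w-z_\ell|^{-2q(1+a_\ell/\kappa)})$. This is summable by Section 2.2, since $2\kappa+2a_\ell<2+2\kappa$. The other atoms are dominated in the same way.

Hence the average of $|\gamma^\varepsilon-\gamma^0(z_\ell)|$ over the disc tends to zero in conditional mean. The same holds with $\gamma^0$ in place of $\gamma^\varepsilon$, and similarly $\gamma^\varepsilon\to\gamma^0$ in $L^1_{\rm loc}$. The conditional moments of $|\gamma^\varepsilon(z)|^{-3/2}$ are locally bounded, so these convergences extend to $1/\gamma$ and $\log|\gamma|$.

Test against bounded continuous $O\ge0$ on whose support $X(\psi_0)$ and the polynomial part of $\gamma$ are bounded. Fatou's lemma on the left and dominated convergence on the right give $T_*(J\mathbb P_r^S)\le\mathbb P^S_{-r}$. The convergence of the disc averages of $1/\gamma$ gives $\gamma'(z_\ell)=1/\gamma(z_\ell)$, so $J\circ T=1/J$. The same inequality for $-r$ gives equality. ∎

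*Proof of Theorem 3.1.* The first two assertions now hold for $r=\pm1$. For $r=0$, insert the weight $\kappa\epsilon_2$ at $y$, so that $J=|x|^{2\kappa}$ with $x=\gamma(y)$. Apply Lemma 2.4 to both sides of $T_*(J\mathbb P_1^y)=\mathbb P^y_{-1}$.

On the left we get $(x,\phi^+,\gamma^+)$ with law $|x|^{2\kappa}dx\otimes\mathbb P_0$. On the right we get $(\phi'',\gamma'')$ with law $\mathbb P_{-2}$, and $1/x=-\xi''(1)$. With $(\tilde\phi,\tilde\gamma)=T(\phi^+,\gamma^+)$, a direct computation gives
$$T(\phi'',\gamma'')=\big(\tilde\phi+e\log|x|^2,\ -x^2\tilde\gamma-x(z-y)\big).$$
The joint law of $x$ and the left side does not depend on $y$. So the law of $(x,\tilde\phi,\tilde\gamma-y/x)$ does not either. Thus $T_*\mathbb P_0$ is invariant under almost every translation of $\tilde\gamma$, hence under all.

So $\mathbb P_0$ is invariant under both unipotent subgroups of ${\rm SL}(2,\mathbb C)$, and therefore under $\gamma\mapsto-1/\gamma$ with the corresponding change of $\phi$. It is also invariant under $\gamma\mapsto-\gamma$. Hence $T_*\mathbb P_0=\mathbb P_0$, and Lemma 3.5 applies.

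Finally, take general $N$, and add a point $y$ of weight $\kappa e_j$, which is allowed since $\langle e_j,e\rangle\le0$. Integrate the resulting identity over $y$ using (2.2). This shows that $J\mathbb P^S_r\otimes|\gamma(y)|^{-2\kappa\langle e_j,e\rangle}\mathsf m_j(dy)$ and $J\mathbb P^S_r\otimes\mathsf m'_j(dy)$ coincide, and that $\gamma'(y)=1/\gamma(y)$ almost everywhere for them. ∎

## 4. Gauge covariance in higher rank

We omit $S$ from the notation. Let $P_i$ be the matrix of the transposition $(i,i+1)$.

**Proposition 4.1.** *If $(d_1,\dots,d_n)$ is balanced and $i<n$, then $P_i\star\mathbb M_{\mathbf d}=\mathbb M_{P_i\mathbf d}$.*

*Proof.* Put $\gamma=v_{i,i+1}$. For $a<i$ put $\eta_a=v_{a,i-1}\xi_{i-1}$ and $\hat v_a=v_{a,i+1}-\gamma v_{ai}$. With $r=d_a-d_i$ and $r'=d_i-d_{i+1}$, the function
$$K_r(z,w)K_{r'}(z,w')-K_r(w',w)K_{r+r'}(z,w')-K_{r'}(w,w')K_{r+r'}(z,w)$$
has no poles in $z$. So it is a polynomial of degree at most $r+r'$. The same holds for $p(z)K_{r'}(z,w')-p(w')K_{r+r'}(z,w')$ when $\deg p\le r$, and symmetrically.

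Integrate these identities against the noises. Given the measures $M_j$ and the earlier noises, all the double Gaussian series converge in $L^2$ by Lemma 2.2. We obtain
$$v_{ai}=p_{ai}+K_r\eta_a,\qquad\hat v_a=\hat p_a-K_{r+r'}(\gamma\eta_a).\tag{4.1}$$
This holds at fixed points and $\mathsf m_{i+1}$-almost everywhere. Here $\hat p_a-p_{a,i+1}$ is a polynomial of degree at most $r+r'$, depending only on the noises, on $p_{i,i+1}$, and on the polynomials of earlier columns. So we may use $\hat p_a$ as the Lebesgue variable in place of $p_{a,i+1}$.

Weight the measure by $J$ and define new variables:

- $(\phi',\gamma')=T(\phi,\gamma)$;
- $\xi'_{i-1}=-\gamma\xi_{i-1}$, $\xi'_{i+1}=\gamma\xi_{i+1}$, and $\xi'_j=\xi_j$ for $|j-i|>1$;
- $p'_{ai}=\hat p_a$ and $\hat p'_a=p_{ai}$;
- the other polynomials unchanged, except that rows $i$ and $i+1$ are exchanged.

By Theorem 3.1, $(\phi',\gamma')$ has the right law, and given it, the new noises have the right controls. So the new variables have law $\mathbb M_{P_i\mathbf d}$.

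Formula (4.1), used in both models, gives $v'_{ai}=\hat v_a$ and $\hat v'_a=v_{ai}$. Hence
$$v'_i=P_i(v_{i+1}-\gamma v_i),\qquad v'_{i+1}=P_iv_{i+1}/\gamma.$$
It follows that $v'_{i+1}\xi'_{i+1}=P_iv_{i+1}\xi_{i+1}$, and so $v'_j=P_iv_j$ for all other $j$. This says that $v'=P_i\cdot v$, where $t$ has the entries $(-1/\gamma,\gamma)$ in positions $i,i+1$. The weight in $\star$ is therefore $J$. Finally $\mathcal I'=\mathcal I(\cdot P_i)$: when $i+1=n$, the factor $|\gamma|^{2\kappa}$ in $\mathsf m'_n$ cancels the one from $v'_n$. ∎

**Proposition 4.2.** *Let $g:E_{\mathbf d}\to E_{\mathbf d'}$ be an isomorphism of balanced bundles with $|\det g|=1$. Then*
$$g\star\mathbb M_{\mathbf d}=|\theta(g)|^{-2(\kappa+n)}\,\mathbb M_{\mathbf d'}.$$

*Proof.* Reorder $\mathbf d$ decreasingly. By the Bruhat decomposition, $g$ is a product of permutations, upper unitriangular automorphisms, and one diagonal matrix $t$ with $|\det t|=1$. Permutations are covered by Proposition 4.1.

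For a polynomial $p$ of degree at most $r'$, the functions $pK_r\eta$ and $K_{r+r'}(p\eta)$ differ by a polynomial of degree at most $r+r'$. So a unitriangular automorphism only changes the $p_{aj}$ in a triangular way. It preserves the measure.

The matrix $t$ acts by $\phi\mapsto\phi+\log|t|^2$ and $v\mapsto tvt^{-1}$. The zero mode and the weight in $\star$ contribute $|t|^{4\rho-2\kappa\mathbf d}$. The polynomials contribute
$$\prod_{a<j}|t_a/t_j|^{-2(d_a-d_j+1)}=|t|^{-4\rho-2n\mathbf d}.$$
The product is $|\theta(t)|^{-2(\kappa+n)}$. ∎

Suppose $E_{\mathbf d,f}$ is isomorphic to a balanced $E_{\mathbf d^*}$. Choose an isomorphism $g:E_{\mathbf d^*}\to E_{\mathbf d,f}$ with $|\det g|=1$. By Proposition 4.2,
$$\mathbb N_f=|\theta(g)|^{2(\kappa+n)}\,g\star\mathbb M_{\mathbf d^*}$$
does not depend on this choice.

**Proposition 4.3 (Change of flag).** *Let $(d_1,\dots,d_{n-1})$ be balanced and $d_n\ge\min_{a<n}d_a$. Then $E_{\mathbf d,f}$ is balanced for almost every $f\in H_{\mathbf d}$. Under $\mathbb M_{\mathbf d}$, the joint law of $f$ and the record is $df\,\mathbb N_f$.*

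*Proof.* We use induction on $d_n$, for all $S$ at once. At the smallest value $\mathbf d$ is balanced and $H_{\mathbf d}=0$, so there is nothing to prove.

Assume the claim for $\mathbf d$, and add a point $y$ of weight $\kappa\epsilon_n$. Apply $h_x\star$ to both sides. By Lemma 2.4, the left side becomes $dx_{\rm free}\otimes\mathbb M_{\mathbf d+\epsilon_n}$, where $x_{\rm free}=(x_a)_{d_a\ge d_n}$. The linear map $(f,x)\mapsto(f^+,x_{\rm free})$ preserves Lebesgue measure.

On the right side choose $\mathbf d^*$ decreasing, and let $x^*$ be the analogue of $x$ for $\mathbb M_{\mathbf d^*}$. By Lemma 2.4, $h_{x^*}\star$ turns this measure into $dx^*\otimes\mathbb M_{\mathbf d^*+\epsilon_n}$, and $\mathbf d^*+\epsilon_n$ is balanced. We have
$$g(y)\binom{x^*}1=t_n\binom x1,\qquad dx^*=|t_n|^{2n}dx.$$
The insertion at $y$ contributes $|t_n|^{2\kappa}$ to $g\star$.

The matrix $g^+=h_xgh_{x^*}^{-1}$ is regular at $y$, because $h_x(y)\binom x1=0$. It has $|\det g^+|=1$. Near infinity, $h_x$ identifies $E_{\mathbf d,f}$ with $E_{\mathbf d+\epsilon_n,f^+}$, and similarly for $h_{x^*}$. So $g^+$ is an isomorphism $E_{\mathbf d^*+\epsilon_n}\to E_{\mathbf d+\epsilon_n,f^+}$.

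For both bundles, consider the exact sequence
$$0\to H^0(E(j))\xrightarrow{\ h\ }H^0(E^+(j))\to\mathbb C\to0,$$
whose last map evaluates the last coordinate at $y$. It is compatible with the monomial volume forms. On the quotient $\mathbb C$, the map $g^+$ is multiplication by $t_n$. Hence $|\theta(g^+)|=|t_n||\theta(g)|$.

The right side therefore becomes
$$df\,dx\;|\theta(g)|^{2(\kappa+n)}|t_n|^{2\kappa+2n}\;g^+\star\mathbb M_{\mathbf d^*+\epsilon_n}=dx_{\rm free}\,df^+\,\mathbb N_{f^+}.$$
Restricting $x_{\rm free}$ to a unit ball completes the induction. ∎

*Proof of Theorem 1.1.* Combine Lemma 2.3 with Proposition 4.2 for $n=N$, $\mathbf d=0$, and use the Jacobian $|t|^{4\rho}$. ∎

## 5. Correspondence with Toda theory

Assume (1.1) and (1.2). For $n\le N$, consider the rank $n$ measure of type
$$\mathbf d=(\mathbf d^{(n)},q_{n+1},\dots,q_N).$$
The entries of $\mathbf d$ sum to zero.

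**Definition 5.1.** For $n<N$ and $\omega\in W_n$, let $\Omega_n(x;\omega)$ be the density of $(v(z_\ell))_\ell$ under
$$\exp\Big(-\Lambda\,\mathcal I(\omega/D)-\Lambda\sum_{j>n}\int|D|^{-2\kappa}d\mathsf m_j\Big)\,\mathbb M^S_{\mathbf d}.\tag{5.1}$$

Shifting the zero mode along $\varpi_n$ shows that $\Omega_n$ is homogeneous of degree $-2s_n$ in $\omega$.

**Lemma 5.2.** *For $n=1$, this definition agrees with (1.3).*

*Proof.* In $\mathfrak a$ we have $\mathbf d=(m-2)\rho-\nu\varpi_1$. The field $\phi+\varpi_1\log|\omega|^2-\rho\log|D|^2$ has chaos measures $|\omega/D|^{2\kappa}\mathsf m_1$ and $|D|^{-2\kappa}\mathsf m_j$ for $j>1$. It has the weights $\alpha_\ell$ at $z_\ell$ and $-\kappa\varpi_1$ at $y_a$. The total charges agree:
$$\kappa\mathbf d-2\rho+\sum\lambda_\ell=-2(1+\kappa)\rho+\sum\alpha_\ell-\nu\kappa\varpi_1 .$$
Compare (2.1) for the two theories. The constant shift $\varpi_1\log|A|^2$ gives $|A|^{-2s_1}$, and the ratio of the two prefactors is $\Theta$. ∎

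**Lemma 5.3.** *For $n<N$ and compact $K\subset U_n^m$, we have $\int_K\int_{W_n}e^{-\|\omega\|^2}\Omega_n(x;\omega)\,d\omega\,dx<\infty$.*

*Proof.* Put $c_j=\langle e_j,c\rangle$. The zero mode has weight $\exp(\sum_j\hat s_jc_j)$, where
$$\hat s_j=\Big\langle\sum\lambda_\ell-2\rho,\varpi_j\Big\rangle+\kappa(d_1+\dots+d_j).$$
The entries of $\mathbf d^{(n)}$ are nonpositive. So the partial sum lies between $-(m-2)\binom{N-j}2$ and $0$. By (1.2), $0<\hat s_j<m-1$.

Realise $M_j$ as $e^{c_j}$ times its value at $c=0$. Let $\mathcal G_j$ be the Gram matrix, at $c=0$, of the functions $w^s/D$, $0\le s\le m-2$, in $L^2(M_j)$. By (2.3) we may replace $\Lambda\mathcal I(\omega/D)$ by $\int|\omega v_n/D|^2dM_n$. The Gaussian integral over $\omega$ is then at most $C\det(1+e^{c_n}\mathcal G_n)^{-1}$. This follows by restricting the quadratic form to the rows $(0,\dots,0,\omega_n)$ with $\deg\omega_n\le m-2$.

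Since $\mathbf d^{(n)}$ is nondecreasing, the $p_{aj}$ are constants or zero. Integrating those with $j>a+1$, under the constraint that $v(z_1)$ is bounded, gives a bounded factor. The entries $v_{j,j+1}$ are conditionally independent given the $M_j$. The combinations $\sum\mu_\ell v_{j,j+1}(z_\ell)$ with $\sum\mu_\ell=0$ form a Gaussian vector, with covariance $e^{c_j}\mathcal G_j$ in a fixed basis. So each of these entries contributes at most $C\det(1+e^{c_j}\mathcal G_j)^{-1}$.

Let $\varepsilon_j$ be the least eigenvalue of $\mathcal G_j$. Integrating over $c$, we bound the integral by
$$C\,\mathbb E\Big[\prod_{j\le n}\varepsilon_j^{-\hat s_j}\prod_{j>n}\Big(\int|D|^{-2\kappa}d\mathsf m_j\Big)^{-\hat s_j/\kappa}\Big].$$
Choose $m-1$ discs $B$ with disjoint closures that avoid $S$, and let $\tau_B$ be the largest atom of $M_j$ in $B$. By Lagrange interpolation, $\varepsilon_j\ge c\min_B\tau_B$. Also $\mathbb E\,\tau_B^{-p}=C\,\mathbb E\,\mathsf m_j(B)^{-p/\kappa}<\infty$ for all $p>0$. Hölder's inequality concludes. ∎

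With homogeneity, this shows that $\Omega_n$ is locally integrable and tempered in $\omega$. The same proof, without $\omega$, shows that $\Omega_N$ is locally integrable.

*Proof of Theorem 1.2.* Fix $2\le n\le N$. Consider the rank $n$ measure of type $(\mathbf d^{(n-1)},q_n,\dots,q_N)$, weighted by $\exp(-\Lambda\sum_{j\ge n}\int|D|^{-2\kappa}d\mathsf m_j)$. Its field $\phi$ and its first $n-1$ columns are those of the rank $n-1$ measure in (5.1). Let $\tilde\Omega_n(x',\gamma,f)$ be the joint density of its values on $S$ and of $f$. We compute it in two ways.

*Change of flag.* For $n<N$, the term $j=n$ of the weight is $\mathcal I((0,\dots,0,1)/D)$. Under $g$ it becomes $\mathcal I(\omega/D)$, where $\omega$ is the last row of $g$. Proposition 4.3 and the Jacobian $|t|^{4\rho}$ give
$$\tilde\Omega_n(x',\gamma,f)=|\theta(g)|^{2(\kappa+n)}\prod_\ell|t_\ell|^{2\lambda_\ell-4\rho}\;\Omega_n(x;\omega).\tag{5.2}$$
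For $n=N$ this holds trivially with $g=1$.

Proposition 4.3 also provides one $\omega\in W_n$ that is surjective with balanced kernel. This property is Zariski open, so it holds generically. For such an $\omega$, take a frame of its kernel and a polynomial column on which it equals $1$. Together they form $g^{-1}$. We scale the frame so that $\det g=1$, and adjust the column so that $f$ has no polynomial part. The irreducible variety of pairs $(f,g)$ thus dominates both the space of $f$ and $W_n$. Hence (5.2) determines each of $\tilde\Omega_n$ and $\Omega_n$ almost everywhere from the other.

*Fourier transform.* For $\eta\in W_{n-1}$, apply the residue theorem to $\eta(z)/(D(z)(z-w))$ in the variable $z$. The series $f$ contains exactly the terms of $1/(z-w)$ that contribute at infinity. Therefore
$$[\eta;\gamma,f]=-\int\frac{\eta\,v_{n-1}}D\,\xi_{n-1}(dw).$$
For $n=N$ the same formula holds, because the pairing annihilates the constants $p_{aN}$ and the constant $K_0-K_{-1}$. By (2.3), the conditional expectation of $e^{2i\,{\rm Im}[\eta;\gamma,f]}$ given the rank $n-1$ configuration is $e^{-\Lambda\mathcal I(\eta/D)}$. Thus the Fourier transform of $\tilde\Omega_n$ in $(\gamma,f)$ is $\Omega_{n-1}(x';\eta)$.

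To justify the exchange of integrals, first use Gaussian test functions. Both sides are then nonnegative, and finite by Lemma 5.3. By homogeneity this shows that $\tilde\Omega_n$ is tempered, and the identity extends to all Schwartz functions. For $n=N$ we work modulo constant translations of $\gamma$.

It remains to find the constant. Divide each component $\eta_a$ by $D$. The quotient pairs with $f_a$ by a unimodular matrix. The remainder is sent to $(\eta_a(z_\ell)/D'(z_\ell))_\ell$ by a map whose determinant has modulus $|\Delta|^{-1}$. For $n=N$ the same determinant arises on the hyperplane of zero sum, since that sum is the coefficient of $z^{m-1}$. The pairing is therefore perfect, and Fourier inversion gives
$$\tilde\Omega_n(x',\gamma,f)=\frac1{\pi^{2\dim W_{n-1}}|\Delta|^{2(n-1)}}\int_{W_{n-1}}e^{2i\,{\rm Im}[\eta;\gamma,f]}\,\Omega_{n-1}(x';\eta)\,d\eta .$$
The sign of the phase is immaterial, as $\Omega_{n-1}$ is even in $\eta$. Together with (5.2) and Lemma 5.2, this proves (1.4) and its invertibility. ∎

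For $N=3$ and $n=2$, take $g=\begin{pmatrix}a&b\\\omega_1&\omega_2\end{pmatrix}$ with $a\omega_2-b\omega_1=1$ and $\deg a,\deg b<m-2$. Then $f$ is the class of $a/\omega_1$, and $\theta(g)$ is the Sylvester determinant. The residue theorem gives $[\eta;\gamma,f]=-\Phi$, which is the formula of Section 1.3.

## Appendix A. Auxiliary results

### A.1. Proof of Lemma 2.2

Fix $c$. The masses $\tilde\tau$ of $M_i$ have control $\tilde{\mathsf m}_i=(1+|w|^2)^{\kappa(d_{i+1}-d_i-2)}\mathsf m_i$. Away from $S$, including near infinity, its mean is comparable to spherical area.

Condition on the increments of the circle averages of $h$ in small disjoint discs around the points of $S$. After changing the additive constant of $h$, these are independent Brownian motions, so they are $o(\log(1/|w-z_\ell|))$. In the disc around $z_\ell$, the scalar conditional covariance is
$$\log\frac{\max(|w-z_\ell|,|w'-z_\ell|)}{|w-w'|}+O(1).$$
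It is bounded below everywhere. Since $\langle e_i,e_{i'}\rangle\le0$ for $i\ne i'$, condition (1.1) gives some $\varepsilon>0$ such that, for distinct labels, the conditional mean of $\prod\tilde{\mathsf m}_i(dw_i)$ is at most
$$C\prod_i\delta(w_i,S)^{2\kappa-2+\varepsilon}\,{\rm area}(dw_i).$$

In particular $\tilde{\mathsf m}_i$ is finite, so the $\tilde\tau$ are almost surely bounded. We may therefore restrict the sum to $\tilde\tau\le R$. Take $q<1$ with $\kappa<q<\kappa+\varepsilon/2$. By subadditivity, the $q$-th power of the restricted sum has mean, given $\phi$, at most $C_R\int\prod\delta^{-2q}\prod d\tilde{\mathsf m}_i$. Now
$$\sup_{w'}\int\delta(w,S)^{2\kappa-2+\varepsilon}\,\delta(w,w')^{-2q}\,{\rm area}(dw)<\infty.$$
Integrating the leaves one at a time gives a finite bound, uniformly in $z$. The same computation allows one more integration against $\tilde{\mathsf m}_j(dz)$. Given $\phi$, the measure $M_j$ is independent of the others, so the conclusion holds at its atoms. ∎

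### A.2. Proof of Lemma 2.3

Condition on the $M_j$ and the polynomials. We show by induction on $j$ that, at finitely many distinct points (fixed points or atoms of $M_j$), the entries $v_{aj}$ with $a<j$ form a nondegenerate Gaussian vector given the earlier noises.

A nonzero linear combination of these entries is, up to a constant, $\int\omega v_{j-1}\xi_{j-1}$. Here $\omega$ is a nonzero row of functions, continuous away from finitely many poles, and it lies in a fixed space of finite dimension $P$. The atoms of $M_{j-1}$ are dense. So we can choose successively $P$ atoms $w_p$ and columns $x_p$ with last entry $1$ such that $\omega\mapsto(\omega(w_p)x_p)_p$ is injective.

The determinant of this map is therefore a nonzero polynomial in the $x_p$. By the induction hypothesis it almost surely does not vanish at $x_p=v_{j-1}(w_p)$. For $j=2$ the $x_p$ have no free entries, and there is nothing to check. Hence the conditional covariance is positive definite. ∎

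## References

[AT] F. Ambrosino, J. Teschner, *Analytic Langlands correspondence from SoV*, arXiv:2510.06991.

[BJRV] J. Barral, X. Jin, R. Rhodes, V. Vargas, *Gaussian multiplicative chaos and KPZ duality*, arXiv:1202.5296.

[CGHL] T. Creutzig, N. Genra, Y. Hikida, T. Liu, *Correspondences among CFTs with different W-algebra symmetry*, arXiv:2002.12587.

[CRV] B. Cerclé, R. Rhodes, V. Vargas, *Probabilistic construction of Toda conformal field theories*, Ann. H. Lebesgue 6 (2023).

[DDX] P. Dimakis, D. Dinh, S. Xu, *Lagrangian correspondences for moduli spaces of Higgs bundles and holomorphic connections*, arXiv:2604.14127.

[DKRV] F. David, A. Kupiainen, R. Rhodes, V. Vargas, *Liouville quantum gravity on the Riemann sphere*, Comm. Math. Phys. 342 (2016).

[F] E. Frenkel, *Affine algebras, Langlands duality and Bethe ansatz*, arXiv:q-alg/9506003.

[GK] K. Gawędzki, A. Kupiainen, *Coset construction from functional integrals*, Nucl. Phys. B 320 (1989).

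[GKR] C. Guillarmou, A. Kupiainen, R. Rhodes, *Probabilistic construction of the $\mathbb H^3$-Wess-Zumino-Witten conformal field theory and correspondence with Liouville theory*, arXiv preprint (2025).

[GNN] G. Giribet, Y. Nakayama, L. Nicolás, *Langlands duality in Liouville-$H_3^+$ WZNW correspondence*, arXiv:0805.1254.

[GT] D. Gaiotto, J. Teschner, *Quantum analytic Langlands correspondence*, arXiv:2402.00494.

[HS] Y. Hikida, V. Schomerus, *$H_3^+$ WZNW model from Liouville field theory*, JHEP 10 (2007) 064.

[KRV] A. Kupiainen, R. Rhodes, V. Vargas, *Local conformal structure of Liouville quantum gravity*, Comm. Math. Phys. 371 (2019).

[L] G. Laumon, *Correspondance de Langlands géométrique pour les corps de fonctions*, Duke Math. J. 54 (1987).

[LP] G. Last, M. Penrose, *Lectures on the Poisson Process*, Cambridge University Press (2017), Chapter 4.

[PY] J. Pitman, M. Yor, *The two-parameter Poisson–Dirichlet distribution derived from a stable subordinator*, Ann. Probab. 25 (1997).

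[R] S. Ribault, *On $\mathfrak{sl}_3$ Knizhnik–Zamolodchikov equations and $W_3$ null-vector equations*, arXiv:0811.4587.

[RT] S. Ribault, J. Teschner, *$H_3^+$ WZNW correlators from Liouville theory*, JHEP 06 (2005) 014.

[RV] R. Rhodes, V. Vargas, *Gaussian multiplicative chaos and applications: a review*, Probab. Surveys 11 (2014).

[S] J. Shalika, *The multiplicity one theorem for ${\rm GL}_n$*, Ann. of Math. 100 (1974).
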